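# Near-optimal sandwiching polynomials for polynomial threshold functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that matching $O(d^2\log^2(2d)/\varepsilon^2)$ Gaussian moments $\varepsilon$-fools every polynomial threshold function of degree $d$, in every dimension. This is optimal up to the factor $\log^2(2d)$. The best previous dimension-free bound was $O_d(\varepsilon^{-2^{O(d)}})$. On the Boolean cube we show that $2^{O(d)}\varepsilon^{-2}\log^3(1/\varepsilon)$-wise independence suffices, which gives the correct power of $\varepsilon$ for every fixed $d$. We also show that polylogarithmic independence fools a majority of $\mathrm{AC}^0$ circuits.

## 1. Introduction

A polynomial threshold function (PTF) of degree $d\ge1$ is a function $\operatorname{sgn}p$, where $p$ is a real polynomial of degree at most $d$ and $\operatorname{sgn}0=1$. We work on $\mathbb R^n$ with the standard Gaussian measure $\gamma$, or on $\{\pm1\}^n$ with the uniform measure. Throughout, $0<\varepsilon<1/2$, and $C,c$ and all constants in $O(\cdot)$ are absolute.

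A *sandwich* for $f$ of degree $k$ and gap $\varepsilon$ is a pair of polynomials of degree at most $k$ with
$$q_-\le f\le q_+\ \text{ everywhere},\qquad \mathbb E(q_+-q_-)\le\varepsilon .$$
If one exists, every distribution $\nu$ with the correct moments up to degree $k$ *$\varepsilon$-fools* $f$, meaning $|\mathbb E_\nu f-\mathbb Ef|\le\varepsilon$. This includes every $k$-wise independent distribution. Determining the independence needed for $d\ge2$ was the main open problem of [DGJSV]; see [DKN].

### Previous results

- For $d=1$, Diakonikolas, Gopalan, Jaiswal, Servedio and Viola [DGJSV] obtained $k=O(\varepsilon^{-2}\log^2(1/\varepsilon))$ on the cube. There $k=\Omega(\varepsilon^{-2}/\log(1/\varepsilon))$ is necessary [BGP]. For Gaussians, $O(\varepsilon^{-2})$ suffices [DKN].
- For $d=2$, Diakonikolas, Kane and Nelson [DKN] obtained $O(\varepsilon^{-8})$ for Gaussians and $\widetilde O(\varepsilon^{-9})$ on the cube.
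- For general $d$, Kane [K1] obtained $O_d(\varepsilon^{-4d\cdot7^d})$ for $k$-wise independent Gaussians. Slot, Tiegel and Wiedmer [STW] extended this to moment matching. I know of no bound better than $O_d(\varepsilon^{-2^{O(d)}})$ on the cube.
- Klivans, Stavropoulos and Vasilyan [KSV] recently obtained the dimension-dependent Gaussian bound $\widetilde O(d^6n^5)$ for constant $\varepsilon$.
- Specially designed generators did better than bounded independence was known to do. For Gaussians they reach seed length $\mathrm{poly}(d/\varepsilon)\log n$ [KM, OST]. On the cube they reach $2^{O(d)}\varepsilon^{-8d-3}\log n$ [MZ] and $O_{d,\delta}(\varepsilon^{-11-\delta}\log n)$ [K2].

### New results

**Theorem 1.** In Gaussian space, every degree-$d$ PTF has a sandwich of gap $\varepsilon$ and degree
$$O\big(d^2\log^2(2d)/\varepsilon^2\big).$$
For $\varepsilon<c$, degree $\Omega(d^2/\varepsilon^2)$ is necessary, even when $n=1$.

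**Theorem 2.** On the cube, every degree-$d$ PTF has a sandwich of gap $\varepsilon$ and degree $2^{O(d)}\varepsilon^{-2}\log^3(1/\varepsilon)$. For $d=1$, degree $O(\varepsilon^{-2})$ suffices.

**Theorem 3.** On the cube:

(a) If $p$ has degree at most $d$ and integer coefficients whose absolute values sum to at most $W\ge1$, then $\operatorname{sgn}p$ has a sandwich of gap $\varepsilon$ and degree
$$O\big(d^2\varepsilon^{-2}(\log W+d\log(2d/\varepsilon))^3\big).$$

(b) A majority of $s\ge2$ circuits in $\mathrm{AC}^0$, each of size at most $s$ and depth $D$, has a sandwich of gap $\varepsilon$ and degree $\varepsilon^{-2}(\log(s/\varepsilon))^{O(D)}$.

Since $k$-wise independent bits need only $O(k\log n)$ random bits, Theorem 2 improves both of the general-degree Boolean generators above. Theorem 3(b) extends Braverman's theorem [Br] to circuits with a majority gate on top. It gives polylogarithmic seed length at inverse-polylogarithmic error. The best previous seed length I know for this class is $2^{O(\sqrt{\log s})}+\mathrm{polylog}(1/\varepsilon)$ [ST], a result that also allows more general top gates.

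Two questions remain open: whether the factor $\log^2(2d)$ in Theorem 1 can be removed, and whether Theorem 2 holds with polynomial dependence on $d$.

### Method

Our construction resembles that of Carneiro and Gonçalves [CG], who extended work of Holt and Vaaler [HV] on one-sided approximation of $\operatorname{sgn}x$. They divide the target by an auxiliary entire function, truncate a transform of the quotient, and multiply back. The resulting gap is a square. Its integral is a norm in a reproducing kernel space weighted by a Hermite–Biehler function.

We borrow this weighted viewpoint, and start from an identity. For $D>0$ and any $r$,
$$\frac1D=r(1+\Delta)+\frac{\Delta^2}{D},\qquad \Delta=1-Dr. \tag{1}$$
We take $D$ to be a polynomial and $r$ a spectral truncation of $1/D$. Integrating (1) over a family of denominators produces polynomials $Q,S$ with $|\operatorname{sgn}p-Q|\le S$ everywhere. Then $Q\pm S$ is a sandwich, and $\mathbb ES$ is controlled by weighted $L^2$ estimates.

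In Gaussian space the vector $(p,\nabla p/a,\nabla^2p/a^2,\dots)$ plays the role of the Hermite–Biehler function. On the cube, $p+i$ does.

## 2. Gaussian space

All norms of tensors are Hilbert–Schmidt norms.

### 2.1 Simultaneous control of all derivatives

**Lemma 4.** Let $T$ be a real trigonometric polynomial of degree at most $d$, and let $\lambda>0$. The set of $\theta\in[0,2\pi)$ such that $|T^{(j)}(\theta)|>\lambda^j|T(\theta)|$ for some $j\ge1$ has measure at most $Cd/\lambda$.

*Proof.* We may assume that $T$ has exact degree $m\ge1$. Factor $e^{imz}T(z)$ as a polynomial in $e^{iz}$, and replace each factor $e^{iz}-\zeta$ with $|\zeta|<1$ by $1-\bar\zeta e^{iz}$. This gives
$$E(z)=c_0e^{-imz}\prod_{l=1}^{2m}(1-b_le^{iz}),\qquad |b_l|\le1,$$
with $|E|=|T|$ on $\mathbb R$ and $|E|\ge|T|$ in the upper half-plane. There the function
$$\psi=\frac{iE'}{E}=\frac12\sum_l\frac{1+b_le^{iz}}{1-b_le^{iz}}$$
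has positive real part, and $\psi(i\infty)=m$. In particular $|E(x+iy)|$ increases with $y>0$.

Put $a=\lambda/4$. The periodic harmonic function $\operatorname{Re}\frac{\psi}{\psi+a}$ takes values in $[0,1]$ and has mean $m/(m+a)$. It is at least $1/2$ wherever $|\psi|\ge a$. Apply the weak $(1,1)$ inequality for the nontangential maximal function. For $\theta$ outside a set of measure $Cd/a$, we get $T(\theta)\ne0$ and $|\psi|<a$ throughout the cone $\{\theta+s+it:|s|\le t,\ t>0\}$.

For such $\theta$ and complex $|z|\le t$, the symmetry $|T(\bar z)|=|T(z)|$ gives
$$|T(\theta+z)|\le|E(\theta+\operatorname{Re}z+it)|\le e^{\sqrt2at}|T(\theta)|.$$
Cauchy's estimate with $t=j/(\sqrt2a)$ yields $|T^{(j)}(\theta)|\le(\sqrt2ea)^j|T(\theta)|\le\lambda^j|T(\theta)|$. ∎

The next lemma is related to the derivative estimates in [K2, KM], and uses Kane's rotation argument. Its point is that all orders are controlled with a single factor $d$.

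**Lemma 5.** Let $p\neq0$ have degree at most $d$, and put $M=\max_{j\ge1}(|\nabla^jp|/|p|)^{1/j}$. Then $\gamma(M>\lambda)\le Cd/\lambda$.

*Proof.* Let $X,Y$ be independent standard Gaussian vectors. The process $T(\theta)=p(X\cos\theta+Y\sin\theta)$ is stationary, so Lemma 4 and Fubini's theorem give
$$\Pr\big[\exists j\ge1:\ |T^{(j)}(0)|>\lambda^j|p(X)|\big]\le Cd/\lambda. \tag{2}$$

Let $V\ne0$ be a vector-valued polynomial of degree at most $m$, where $m\ge1$. Let $Z$ be an independent standard Gaussian in its target space. Given $X$, the Paley–Zygmund inequality shows that $|\langle Z,\nabla V(X)Y\rangle|\ge|\nabla V(X)|/2$ with probability at least $1/16$. Also $|\langle Z,V(X)\rangle|>6|V(X)|$ with probability at most $1/36$. The case $j=1$ of (2), applied to $\langle Z,V\rangle$, therefore gives $\gamma(|\nabla V|>\lambda|V|)\le Cm/\lambda$. Hence
$$\mathbb E\log^+\frac{|\nabla V|}{m|V|}\le C_0. \tag{3}$$

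Now let $H(y)$ have degree $j$ and leading part $\langle B,y^{\otimes j}\rangle$, with $B\neq0$ symmetric. Apply (3) to $V=\nabla^iH$ with $m=j-i$, for $0\le i<j$. Since $\nabla^jH=j!B$, the product of the $j$ ratios is $|B|/|H|$. Thus $\mathbb E\log^+(|B|/|H|)\le C_0j$, and Markov's inequality gives
$$\Pr\big[|H(Y)|\ge e^{-2C_0j}|B|\big]\ge1/2.$$

For fixed $X=x$, the derivative $T^{(j)}(0)$ is a polynomial in $Y$ of degree at most $j$. Its degree-$j$ part is $\langle\nabla^jp(x),Y^{\otimes j}\rangle$. So if $M(x)>e^{2C_0}\lambda$, the event in (2) has conditional probability at least $1/2$. The lemma follows. ∎

### 2.2 The weight

Fix $p\ne0$ and $a>0$. Define
$$\Phi=(a^{-j}\nabla^jp)_{0\le j\le d},\qquad w=|\Phi|^2,\qquad \sigma=1-p^2/w.$$
The polynomial $w$ has degree at most $2d$. It is bounded below by a positive constant, because some derivative of $p$ is a nonzero constant.

We have $\sigma\le\min\big(1,\sum_{j\ge1}(M/a)^{2j}\big)\le\min(1,2M^2/a^2)$. Lemma 5 therefore gives
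$$\mathbb E\sigma\le Cd/a. \tag{4}$$
Since $|\nabla\Phi|^2=a^2(w-p^2)$,
$$|\nabla w|^2\le4a^2\sigma w^2. \tag{5}$$
Taylor's formula, applied to each component of $\Phi$, gives
$$|\Phi(x+u)|\le\Lambda(a|u|)\,|\Phi(x)|,\qquad \Lambda(s):=2\sum_{i=0}^d\frac{s^i}{i!}. \tag{6}$$

**Lemma 6.** There is a bounded linear map $A$ from $L^2(\gamma)$ into the polynomials of degree at most $m=O(a^2\log^2(2d))$ with the following property. If $f$ is smooth, $f$ and $\nabla f$ are bounded, and $0\le s\le5$, then
$$\mathbb E[w^s(f-Af)^2]\le Ca^{-2}\,\mathbb E[w^s|\nabla f|^2].$$

*Proof.* We use the wave-equation method of Cheeger, Gromov and Taylor [CGT]. Let $N=\nabla^*\nabla$ be the Ornstein–Uhlenbeck operator, which multiplies Hermite polynomials of degree $j$ by $j$. Its wave equation has unit propagation speed: $\cos(t\sqrt N)f$ is supported within Euclidean distance $|t|$ of the support of $f$. This is the standard local energy estimate; see also [Si].

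For $t>0$ define
$$H_t=\int_0^t(t-u)\cos(u\sqrt N)\,du,\qquad U_t=H_t\nabla^*.$$
Then $NH_t=I-\cos(t\sqrt N)$ and $\|U_t\|=\|\sqrt NH_t\|\le t$. So $U_t$ extends to all $L^2$ vector fields and enlarges supports by at most $t$. It satisfies $U_t\nabla f=f-\cos(t\sqrt N)f$.

Put $v=w^{s/2}$ and $\beta=\Lambda(at)^5$. By (6), $v$ changes by a factor of at most $\beta$ over distance $t$. Decompose $\mathbb R^n$ into the sets $\{\beta^i\le v<\beta^{i+1}\}$, $i\in\mathbb Z$. The $(i,l)$ block of $vU_tv^{-1}$ vanishes unless $|i-l|\le2$, and each block has norm at most $\beta^3t$. Consequently
$$\big\|v\big(f-\cos(t\sqrt N)f\big)\big\|_2\le5t\,\Lambda(at)^{15}\,\|v\nabla f\|_2. \tag{7}$$

Let
$$G(u)=\prod_{j=1}^d\frac{\sin(2u/j)}{2u/j}.$$
For $0\le i\le d$ we have $|G(u)|\le i!/(2|u|)^i$. Hence $|G(u)|\Lambda(|u|)\le4$ and $|G(u)|\le\min(1,1/|u|)$. Also $G\ge1/2$ on $[-1/2,1/2]$.

Let $\kappa(t)=c_1aG(at)^{18}$, where $c_1\le2^{18}$ is chosen so that $\int\kappa=1$. The Fourier transform of $\kappa$ vanishes at frequencies above $36a(1+\log d)$. Therefore
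$$A=\int_{\mathbb R}\kappa(t)\cos(t\sqrt N)\,dt$$
maps into polynomials of degree at most $(36a(1+\log d))^2$. Integrating (7) against $\kappa$ proves the lemma, because
$$\int\kappa(t)\,|t|\,\Lambda(a|t|)^{15}\,dt\le C\int a|t|\,|G(at)|^3\,dt\le C/a.\qquad∎$$

Suppose that $f=F(w)$ is bounded, where $F$ is smooth and $|uF'(u)|\le3|F(u)|$ for $u>0$. Then (5) and Lemma 6 give
$$\mathbb E[w^s(f-Af)^2]\le C\,\mathbb E[\sigma w^sf^2],\qquad 0\le s\le5. \tag{8}$$

### 2.3 Proof of Theorem 1

**From the sign to $p/\sqrt w$.** Since $|p|\le\sqrt w$, we have everywhere
$$|\operatorname{sgn}p-p/\sqrt w|=1-|p|/\sqrt w\le\sigma. \tag{9}$$
Put $r=A(1/w)$ and $\Delta=1-wr$. By (8), $\mathbb E\Delta^2\le C\mathbb E\sigma$. By (1), the polynomial $S_0=1-p^2r(1+\Delta)$ equals $\sigma+p^2\Delta^2/w$. Thus
$$\sigma\le S_0,\qquad \mathbb ES_0\le C\,\mathbb E\sigma. \tag{10}$$

**Approximating $p/\sqrt w$.** For $y>0$ let $D_y=w^2+y^4$. With $c_2=2\sqrt2/\pi$,
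$$\frac1{\sqrt w}=c_2\int_0^\infty\frac{y^2}{D_y}\,dy. \tag{11}$$
Define the polynomials
$$r_y=wA\Big(\frac1{wD_y}\Big),\qquad \Delta_y=1-D_yr_y,\qquad F_y=A\Big(\frac w{D_y}\Big)-w^2A\Big(\frac1{wD_y}\Big).$$
Since $1/w=w/D_y+y^4/(wD_y)$ and $A$ is linear,
$$\Delta_y=\Delta+wF_y .$$
We can also write
$$F_y=w^2(I-A)\Big(\frac1{wD_y}\Big)-(I-A)\Big(\frac w{D_y}\Big).$$
Applying (8) with $s=5$ and with $s=1$ gives $\mathbb E[wF_y^2]\le C\,\mathbb E[\sigma w^3/D_y^2]$.

The integral $\int_0^\infty yw^3D_y^{-2}\,dy$ is an absolute constant, as one sees by substituting $y=u\sqrt w$. Therefore
$$S_1=\int_0^\infty y\,wF_y^2\,dy\quad\text{satisfies}\quad \mathbb ES_1\le C\,\mathbb E\sigma .$$
The integrand lies in a fixed finite-dimensional space of polynomials, and its $L^1(\gamma)$ norm is integrable in $y$. So the integral converges everywhere, and $S_1$ is a polynomial.

Young's inequality gives $w^{3/2}y\le D_y$. Hence
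$$\frac{|p|\,y^2\Delta_y^2}{D_y}\le2\Delta^2\,\frac{\sqrt w\,y^2}{D_y}+2y\,wF_y^2.$$
By this bound, (1) and (11), the integral
$$Q=c_2\int_0^\infty p\,y^2\,r_y(1+\Delta_y)\,dy$$
converges absolutely at every point, and
$$|p/\sqrt w-Q|\le2\Delta^2+2c_2S_1.$$
As a pointwise limit of polynomials of bounded degree, $Q$ is a polynomial.

**Conclusion.** Set $S=S_0+2\Delta^2+2c_2S_1$. By (9) and (10), $|\operatorname{sgn}p-Q|\le S$ everywhere. By (4), $\mathbb ES\le Cd/a$. Both $Q$ and $S$ have degree at most $2m+10d$. Taking $a$ to be a large constant times $d/\varepsilon$ proves the upper bound.

**Lower bound.** This is the classical quadrature argument. Let $\nu$ be the Gauss–Hermite quadrature measure with $m=k+2$ nodes. It matches the moments of $\gamma$ up to degree $2m-1$. Its nodes are the zeros of a solution of $u''+(m+\frac12-\frac{x^2}4)u=0$, so by Sturm comparison they are at least $\pi/\sqrt{m+1/2}$ apart.

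By Chebyshev's inequality, the $O(\sqrt m)$ nodes in $[-2,2]$ carry mass at least $3/4$. So some set of at most $d$ nodes has mass $\beta\ge c\min(1,d/\sqrt m)$. Let $p\neq 0$ have degree at most $d$ and vanish exactly there. Then $\operatorname{sgn}p+\operatorname{sgn}(-p)$ has mean $0$ under $\gamma$ and mean $2\beta$ under $\nu$. If both PTFs have sandwiches of degree $k$ and gap $\varepsilon$, then $\beta\le\varepsilon$. For small $\varepsilon$ this forces $k=\Omega(d^2/\varepsilon^2)$. ∎

## 3. The cube: polynomials with a margin

Write $\chi_S=\prod_{i\in S}x_i$. We use hypercontractivity [O]: if $\deg f\le j$ and $q\ge2$, then $\|f\|_q\le(q-1)^{j/2}\|f\|_2$. Two standard consequences, for $\deg f\le d$, are
$$\|f\|_2\le3^d\|f\|_1,\qquad \Pr\big[|f|\ge\|f\|_2/2\big]\ge\tfrac9{16}9^{-d}. \tag{12}$$

The next lemma approximates $1/(1+p^2)$ by an average of weighted reproducing kernels. Related dimension counts underlie the recent influence bounds in [G, OAI].

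**Lemma 7.** Let $\deg p\le d$, $w=1+p^2$ and $0<h\le1$. There is a function $g$, depending continuously on $p$, such that
$$0\le wg\le1,\qquad \mathbb E(1-wg)\le dh,\qquad \sum_Se^{h^2|S|/10}\,\hat g(S)^2\le1.$$

*Proof.* Let $\mathcal P_j$ be the space of real functions of degree at most $j$, and let $N_j=\dim\mathcal P_j$. The diagonal of the reproducing kernel of $\mathcal P_j$ for the weight $w$ is
$$K_j(x)=\max\{q(x)^2:\ q\in\mathcal P_j,\ \mathbb E[wq^2]=1\}.$$
It is the sum of the squares of an orthonormal basis, so $\mathbb E[wK_j]=N_j$.

For $q\in\mathcal P_j$, the polynomial $(p+i)q$ has degree at most $j+d$ and squared modulus $wq^2$. Cauchy–Schwarz in its Fourier expansion gives $wK_j\le N_{j+d}$ pointwise.

Put $t=e^{-h}$ and
$$g=\frac{1-t}{(1+t)^n}\sum_{j\ge0}t^{j+d}K_j .$$
Since $(1-t)\sum_jt^jN_j=(1+t)^n$, we get $0\le wg\le1$ and $\mathbb E[wg]=t^d\ge1-dh$.

Let $G_j=(\mathbb E[w\chi_I\chi_J])_{|I|,|J|\le j}$ be the Gram matrix, so that $K_j=\sum_{I,J}(G_j^{-1})_{IJ}\chi_I\chi_J$. Since $w\ge1$, we have $0\preceq G_j^{-1}\preceq\mathrm{Id}$. Padding these matrices with zeros gives
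$$0\preceq(1-t)\sum_jt^{j+d}G_j^{-1}\preceq\operatorname{diag}(t^{|I|}).$$
Define the probability weights $\pi_I=t^{|I|}/(1+t)^n$. It follows that there is a symmetric matrix $\Gamma$ of operator norm at most $1$ with
$$\hat g(S)=\sum_I\Gamma_{I,I\triangle S}\sqrt{\pi_I\pi_{I\triangle S}} .$$
We have $\sum_I\sqrt{\pi_I\pi_{I\triangle S}}=\rho^{|S|}$, where
$$\rho=\frac{2\sqrt t}{1+t}=\frac1{\cosh(h/2)}\le e^{-h^2/10}.$$
By Cauchy–Schwarz,
$$\sum_S\rho^{-|S|}\hat g(S)^2\le\sum_{I,J}\Gamma_{IJ}^2\sqrt{\pi_I\pi_J}\le\sum_I\pi_I\sum_J\Gamma_{IJ}^2\le1.\qquad∎$$

**Lemma 8.** In the setting of Lemma 7, let $r$ be the part of $g$ of degree at most $m$, where
$$m\ge Ch^{-2}\big(\log(1+\|p\|_2^2)+d\log(2d/h)\big)$$
and $C$ is large enough. Then $\mathbb E(1-wr)^2\le4dh$.

*Proof.* Let $g_j$ be the degree-$j$ part of $g$. For $j\ge1$, Hölder's inequality and hypercontractivity give
$$\|wg_j\|_2\le\|w\|_{2j+2}\,\|g_j\|_{2+2/j}\le3(4j+3)^d(1+\|p\|_2^2)\,e^{-h^2j/20}.$$
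The sum over $j>m$ is at most $(1+\|p\|_2^2)(C'd/h^2)^{d+1}e^{-h^2m/40}$ for an absolute constant $C'$. This is at most $\sqrt h$. Also $\|1-wg\|_2^2\le\mathbb E(1-wg)\le dh$. The triangle inequality finishes the proof. ∎

**Proposition 9.** Let $\deg p\le d$, $\|p\|_2\le1$ and $0<\theta\le1$. Put $L=\log(1/\theta)+d\log(2d/\varepsilon)$. Then $\operatorname{sgn}p$ has a sandwich of degree $O(d^2L^3/\varepsilon^2)$ and gap at most
$$C\varepsilon+4\Pr[|p|\le\theta].$$

*Proof.* Put
$$y_0=\varepsilon^2\theta,\qquad z=\varepsilon\theta,\qquad y_1=1/\varepsilon,\qquad w_y=1+(p/y)^2,\qquad h=\frac{\varepsilon}{dL}.$$
For $y\in[y_0,y_1]$, apply Lemma 8 to $p/y$. Since $d\log L\le d\log d+L$, one value $m=O(L/h^2)$ works for all these $y$. We obtain polynomials $r_y$, continuous in $y$, such that $\Delta_y=1-w_yr_y$ satisfies $\mathbb E\Delta_y^2\le4\varepsilon/L$.

Define
$$f=\frac2\pi\int_{y_0}^{y_1}\frac{p}{p^2+y^2}\,dy,\qquad Q=\frac2\pi\int_{y_0}^{y_1}\frac py\,r_y(1+\Delta_y)\,\frac{dy}y.$$
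Identity (1) and the bound $|p/y|/w_y\le1/2$ give
$$|f-Q|\le\frac1\pi\int_{y_0}^{y_1}\Delta_y^2\,\frac{dy}y.$$

We always have $|\operatorname{sgn}p-f|\le1$. When $p\ne0$, the integral defining $f$, extended to $(0,\infty)$, equals $\operatorname{sgn}p$. So in that case $|\operatorname{sgn}p-f|\le y_0/|p|+|p|/y_1$. Considering $|p|\ge z$ and $|p|<z$ separately, we get
$$|\operatorname{sgn}p-f|\le\varepsilon(2+p^2)+2/w_z.$$
By (1), the polynomial $U=r_z(1+\Delta_z)+\Delta_z^2$ satisfies $1/w_z\le U\le1/w_z+\Delta_z^2$. Hence $|\operatorname{sgn}p-Q|\le S$, where
$$S=\varepsilon(2+p^2)+2U+\frac1\pi\int_{y_0}^{y_1}\Delta_y^2\,\frac{dy}y.$$
Finally, $\mathbb E[1/w_z]\le\varepsilon^2+\Pr[|p|\le\theta]$ and $\log(y_1/y_0)\le3L$. Thus $\mathbb ES\le C\varepsilon+2\Pr[|p|\le\theta]$. Both $Q$ and $S$ have degree at most $2m+4d$. ∎

### Proof of Theorem 3

In both parts it suffices to obtain gap $O(\varepsilon)$ and then rescale $\varepsilon$.

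(a) Apply Proposition 9 to $(p+\frac12)/(W+1)$ with $\theta=1/(2W+3)$. This polynomial has the same sign as $p$, and its absolute value always lies in $(\theta,1]$.

(b) Write the function as $\operatorname{sgn}P$ with $P=\sum_{i\le s}C_i-\tau+\frac12$. Here the $C_i$ are the $\{0,1\}$-valued circuits and $0\le\tau\le s$ is an integer. Note that $|P|\ge1/2$.

Tal's form [T] of Braverman's theorem states that $(\log(s/\delta))^{O(D)}$-wise independence $\delta$-fools circuits of size $s$ and depth $D$. By linear programming duality [Ba], such circuits have sandwiches of that degree and gap $2\delta$. So there are sandwiches $l_i\le C_i\le u_i$ of gap $\varepsilon/s$ and degree $d=(\log(s/\varepsilon))^{O(D)}$.

Put $p=\sum_il_i-\tau+\frac12$ and $R=\sum_i(u_i-l_i)$. Then $|P-p|\le R$ and $\mathbb ER\le\varepsilon$. Consequently
$$|\operatorname{sgn}P-\operatorname{sgn}p|\le4R,\qquad \Pr[|p|\le1/4]\le4\varepsilon,\qquad \|p\|_2\le3^d(s+1),$$
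where the last bound uses (12). Apply Proposition 9 to $p/(3^d(s+1))$ with $\theta=1/(4\cdot3^d(s+1))$, and widen the sandwich by $4R$ on each side. ∎

## 4. The cube: arbitrary coefficients

We create a margin by querying variables. The first step follows the route from influence to anticoncentration used in [MNV, G].

**Lemma 10.** Let $u$ have degree $j\le d$, and let $B_1,\dots,B_b$ be disjoint sets of coordinates. Suppose that $\sum_{S\subseteq B_i,\,|S|=j}\hat u(S)^2\ge\lambda^2>0$ for every $i$. Then
$$\Pr[|u|\le\lambda/4]\le Cd\,9^d\sqrt{\log(2b)/b}.$$

*Proof.* First let $q$ have degree at most $d$ on $\{\pm1\}^b$, and let $\phi=1/(1+q^2)$. The function $g$ of Lemma 7 satisfies $\|\phi-g\|_2^2\le dh$. Therefore
$$\sum_{|S|\ge i}\hat\phi(S)^2\le2dh+2e^{-h^2i/10}.$$
This also holds trivially for $h>1$. Choose $h^2=10\log(2b)/i$ and sum over $1\le i\le b$ to get
$$\sum_S|S|\,\hat\phi(S)^2\le Cd\sqrt{b\log(2b)}. \tag{13}$$
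(A version without the logarithm is proved in [G].)

Now put $F=1/(1+(4u/\lambda)^2)$. Let $x,x'$ be independent and uniform, and let $x^{(i)}$ be $x$ with block $B_i$ taken from $x'$. For $z\in\{\pm1\}^b$, let $x(z)$ be $x$ with every block $B_i$ such that $z_i=-1$ taken from $x'$. Then $u(x(z))$ has degree at most $d$ in $z$. Flipping $z_i$ produces a pair of points distributed as $(x,x^{(i)})$. Averaging (13) over $x,x'$ gives
$$\sum_i\mathbb E\big(F(x)-F(x^{(i)})\big)^2\le Cd\sqrt{b\log(2b)}.$$

Fixing the variables outside $B_i$ does not change the degree-$j$ coefficients inside $B_i$. By (12), given any $x$, we have $|u(x^{(i)})|\ge\lambda/2$ with probability at least $\frac9{16}9^{-d}$. In that case $F(x^{(i)})\le1/5$. On the other hand, $F(x)\ge1/2$ when $|u(x)|\le\lambda/4$. So the left side above is at least $c\,b\,9^{-d}\Pr[|u|\le\lambda/4]$. ∎

The next lemma is in the spirit of the regularity lemma of [DSTW]. For a leaf $\ell$ of a decision tree, $p_\ell$ denotes the restriction of $p$ to that leaf.

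**Lemma 11.** Let $\deg p\le d$. There are a decision tree of depth $2^{O(d)}\varepsilon^{-2}\log^3(1/\varepsilon)$ and a number $\theta\in(0,1)$ with $\log(1/\theta)=O(d^3\log(1/\varepsilon))$ such that the following holds. With probability at least $1-\varepsilon$, a uniform point $x$ and its leaf $\ell$ satisfy
$$p_\ell\equiv0\quad\text{or}\quad|p(x)|>\theta\|p_\ell\|_2.$$

*Proof.* Put $\eta=9^{-d}\varepsilon/(16d)$. Choose an even integer $b\geq 1/\eta$ with $b=2^{O(d)}\varepsilon^{-2}\log(1/\varepsilon)$, so large that the bound in Lemma 10 for $b/2$ blocks is at most $\eta$. Put
$$\kappa=\eta b^{-d}/32,\qquad \theta=\eta\kappa^{d+1}.$$

The tree is built in rounds. At the start of a round, stop if the current restriction of $p$ is zero. Otherwise normalize it to have $L^2$ norm $1$, and set $u=p$ and $j=d$. We maintain $\deg u\le j$ and write $\Sigma=\sum_{|S|=j}\hat u(S)^2$. Repeatedly apply the first applicable rule:

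1. If $\|u\|_2^2>1/\eta$, stop.
2. If $j=0$, so that $u$ is constant, stop if $|u|\ge1/4$, and otherwise begin a new round.
3. If $\Sigma\le\kappa^{2j}$, delete the degree-$j$ part of $u$ and decrease $j$ by one.
4. If some set $J$ of at most $db$ variables meets sets $S$ carrying more than half of $\Sigma$, query $J$ and restrict $u$.
5. Otherwise, stop.

*Length of a round.* Rule 4 at least halves $\Sigma$. So it is used $O(\log(\eta^{-1}\kappa^{-2d}))=O(d^2\log b)$ times for each $j$. A round therefore makes $O(d^4b\log b)$ queries.

*Leaves created by rule 5.* Assign the free variables independently and uniformly to $b$ blocks. Let $W_i\le\Sigma$ be the degree-$j$ Fourier weight inside block $i$. Since rule 4 does not apply, the sets avoiding any given $db$ variables carry weight at least $\Sigma/2$. Hence
$$\mathbb E\prod_{i=1}^bW_i=b^{-jb}\sum_{\substack{S_1,\dots,S_b\ \text{disjoint}\\|S_i|=j}}\ \prod_i\hat u(S_i)^2\ge(b^{-j}\Sigma/2)^b.$$
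Fix a partition attaining this bound. Since every $W_i\le\Sigma$, at least $b/2$ blocks have $W_i\ge b^{-2j}\Sigma/4\ge(\kappa^jb^{-d}/2)^2$. By Lemma 10, on this leaf
$$\Pr\big[|u|\le\kappa^jb^{-d}/8\big]\le\eta. \tag{14}$$

*Errors in one round.* A part deleted at level $i$ has norm at most $\kappa^i$ on the subcube where it is deleted. So its absolute value at $x$ exceeds $\kappa^i/\eta$ with probability at most $\eta$. Except with probability $d\eta$, the round therefore ends with
$$|p(x)-u(x)|\le2\kappa^{j+1}/\eta=\kappa^jb^{-d}/16. \tag{15}$$
During the round, $\|u\|_2^2$ is a supermartingale and the squared norm of the restriction of $p$ is a martingale. Both start at $1$. So rule 1 is used with probability at most $\eta$, and the final restriction of $p$ has norm above $1/\eta$ with probability at most $\eta$.

Outside these events and the event in (14), any stop has $|p(x)|>\kappa^{d+1}\ge\theta\|p_\ell\|_2$. Thus a round ends in a stop that violates the conclusion with probability at most $(d+3)\eta$.

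*Number of rounds.* If (15) holds and a new round begins, then $|p(x)|<1/2$. By (12), a new round begins with probability at most
$$1-\tfrac9{16}9^{-d}+d\eta\le1-\tfrac129^{-d}.$$
So the expected number of rounds is at most $2\cdot9^d$. Truncate the tree after $\lceil2\cdot9^d\log(2/\varepsilon)\rceil$ rounds. The total failure probability is at most $2\cdot9^d(d+3)\eta+\varepsilon/2\le\varepsilon$, and the depth is as claimed. ∎

### Proof of Theorem 2

**General $d$.** Take the tree of Lemma 11. On a leaf with $p_\ell\equiv0$, the PTF is constant. On every other leaf, apply Proposition 9 to $p_\ell/\|p_\ell\|_2$, which gives a sandwich of degree $O(d^{11}\varepsilon^{-2}\log^3(1/\varepsilon))$.

Multiply each sandwich by the indicator of its leaf, and sum over the leaves. The degree increases by at most the depth of the tree, and the total gap is $O(\varepsilon)$. Rescaling $\varepsilon$ proves the first assertion.

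**The case $d=1$.** Here we use the one-variable extremal functions directly, together with a Taylor expansion as in [DKN]. Beurling's functions $B_\pm$ are entire of exponential type $2\pi$ and bounded on $\mathbb R$. They satisfy [V]
$$B_-\le\operatorname{sgn}\le B_+,\qquad B_+(x)-B_-(x)=2\Big(\frac{\sin\pi x}{\pi x}\Big)^2.$$

Let $p=\sum_ia_ix_i-\tau$ with $|a_1|\ge|a_2|\ge\cdots$. Fix $k\ge1$ and put $T=\sum_{i>k}a_ix_i$. If $T\equiv0$, then $\operatorname{sgn}p$ itself has degree at most $k$. Otherwise let $\lambda=\max(|a_k|,\|T\|_2/\sqrt k)$.

Every interval of length $\lambda$ contains $p(x)$ with probability $O(k^{-1/2})$. If $\lambda=|a_k|$, this is Erdős's Littlewood–Offord bound for the first $k$ variables. Otherwise it follows from the Berry–Esseen theorem for $T$. Summing over intervals gives $\mathbb E(B_+-B_-)(p/\lambda)=O(k^{-1/2})$.

Expand $B_\pm(p/\lambda)$ in powers of $T$ to order $2m-1$, where $m=110k$. The coefficients depend only on $x_1,\dots,x_k$, so they have degree at most $k$. By Bernstein's inequality, the remainder is bounded by the polynomial $R=C(2\pi T/\lambda)^{2m}/(2m)!$. Since $\mathbb ET^{2m}\le(2m-1)!!\,\|T\|_2^{2m}$,
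$$\mathbb ER\le C(2\pi^2k)^m/m!\le C2^{-m}.$$
Add $R$ to the upper Taylor polynomial and subtract it from the lower one. This is a sandwich of degree at most $221k$ and gap $O(k^{-1/2})$. Take $k=\lceil C/\varepsilon^2\rceil$. ∎
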